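\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lm}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{co}{Corollary}[section]
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\dv}{{\rm div}}
\newcommand{\CP}{{\bf CP}^2}
\newcommand{\CPb}{\overline{\bf CP}{}^2}
\newcommand{\R}{{\bf R}}
\newcommand{\pf}{\noindent Proof.\\}
\begin{document}

\title{EINSTEIN-WEYL EQUATIONS, INSTANTONS AND THE TOPOLOGY OF 4-MANIFOLDS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the fundamental groups of compact oriented 4-manifolds that carry an Einstein-Weyl geometry $(g,A)$ with $dA\neq0$. They are the finite subgroups of $SO(4)$ whose stabilizers on $S^3$ are cyclic, and each occurs for infinitely many manifolds. A simply connected spin 4-manifold carries such a geometry if and only if it is a connected sum of copies of $S^2\times S^2$. We also find such geometries on every connected sum of copies of $\CP$ and $\CPb$ with $\chi\geq3|\tau|$. The solutions are obtained by inserting Schwarzschild, Taub-NUT and Taub-bolt instantons into a collapsed circle bundle over $S^3$, near equilibria of a Coulomb energy.
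\end{abstract}

\section{Introduction}

Twistor theory solves the Einstein equations in four dimensions when half of the Weyl tensor vanishes. Nurowski \cite{N} extended this picture to Weyl geometries $(g,A)$. He expressed the full Einstein-Weyl equations on the twistor bundles, and showed that together with self-duality they are the integrability conditions of an almost hermitian structure. On a compact Riemannian manifold, however, the integrable case forces $dA=0$ \cite{PS}, and the geometry is then locally that of an Einstein metric. We call solutions with $dA\neq0$ {\it non-closed}. In the compact case all of them lie beyond the twistor construction.

We ask which compact 4-manifolds carry non-closed solutions. Such a manifold has a Killing field \cite{Tod} and a finite fundamental group, and its Euler characteristic and signature satisfy $2\chi\geq3|\tau|$ \cite{PPS}. The classical examples have cohomogeneity one and are finitely covered by $S^4$, $\CP$, $S^2\times S^2$ or $\CP\#\CPb$ \cite{PS,MPPS}; see \cite{CP} for a survey.

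Our main result, Theorem 6.2, is the complete list of fundamental groups in the oriented case. It contains, for instance, the group of every spherical 3-manifold. When the group is not cyclic the solutions have only the one continuous symmetry that the equations force on them. We know of no earlier compact examples of this kind. Theorem 6.1 gives the complete list of simply connected spin manifolds, and existence on non-spin connected sums of $\CP$ and $\CPb$ with $\chi\geq3|\tau|$. The non-spin classification remains incomplete, since we do not decide the range $\frac32|\tau|\leq\chi<3|\tau|$.

The Einstein case has advanced very recently. Ozuch \cite{Oz} constructed positive Einstein metrics on infinitely many 4-manifolds, and Li and Sun \cite{LS} treat compact toric Einstein 4-manifolds. A nondegenerate Einstein metric with a Killing field can be deformed to non-closed solutions. The examples of Theorem 6.1 are toric, so that theorem may overlap with what can be deduced in this way. The manifolds with non-cyclic group in Theorem 6.2 admit no effective action of a 2-torus at all.

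Section 2 recalls the form that the equations take on a compact manifold. The starting point of the construction is that $S^1\times S^3$ solves them for every length of the circle, with cosmological constant zero. A small positive cosmological constant can therefore balance finitely many small positive masses.

Section 3 describes the three instantons that supply these masses. Its main statement, Lemma 3.1, says that their only decaying invariant deformations are translations. It is proved in the Appendix, by linearizing arguments from the static uniqueness theorems \cite{Rob,BM}. See \cite{BGL,AA} for related rigidity results.

Section 4 constructs approximate solutions. Section 5 corrects them up to one vector for each instanton, and identifies these vectors to leading order with Coulomb forces on $S^3$ (Theorem 5.1). The analytic scheme is a familiar one. Instantons were inserted into a collapsing circle bundle by Foscolo \cite{Fo}, black hole metrics were used for filling by Anderson \cite{An}, and balancing conditions for Einstein gluing appear in \cite{BK}.

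Section 6 solves the balancing conditions and derives the topological results.

\section{Summary of the compact case}

{\bf 2.1 The equations}\\

\noindent
Metrics are positive definite, and compact manifolds are connected, oriented and without boundary. A Weyl geometry is a class of pairs $(g,A)\sim(e^{2\varphi}g,A-2d\varphi)$. In dimension four it is Einstein-Weyl if $\Ric_{ij}-A_{(i;j)}+\frac12A_iA_j$ is proportional to $g_{ij}$ \cite[Appendix A]{N}.

On a compact manifold the class contains a pair with $\dv A=0$, unique up to a constant scale \cite{Ga}. For an Einstein-Weyl geometry this pair has $A=2K^\flat$, where $K$ is a Killing field \cite{Tod}. For a symmetric 2-tensor $T$ and a 1-form $\omega$ put
$$\hat T=T-\tfrac12(\tr T)g,\qquad BT=\dv\,\hat T,\qquad(\delta^*\omega)_{ij}=\omega_{(i;j)},$$
$$P=B\delta^*=\tfrac12(\nabla^i\nabla_i+\Ric).$$
We also apply $\delta^*$ and $P$ to vector fields, using the metric. Define
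$$E(g,\lambda)=\Ric+2K^\flat\otimes K^\flat-2|K|^2g-\lambda g .$$
A Killing field satisfies $\dv(K^\flat\otimes K^\flat)=-\frac12d|K|^2$. Hence
\begin{equation}\label{bianchi}
B_gE(g,\lambda)=0
\end{equation}
for {\it every} $K$-invariant metric $g$ and every constant $\lambda$. It follows that the Einstein-Weyl equations for $(g,2K^\flat)$ are equivalent to
\begin{equation}\label{ew}
E(g,\lambda)=0\quad\mbox{for some constant }\lambda.
\end{equation}
A solution is non-closed if $K$ is not parallel, in particular if $K\not\equiv0$ has a zero. In the non-closed case Bochner's formula gives $\lambda\int|K|^2=\int|\nabla K|^2>0$. Then $\Ric\geq\lambda g>0$, so $\pi_1$ is finite and $\chi>0$.\\

\noindent
{\bf 2.2 Reduction to three dimensions}\\

\noindent
Where $K=\partial_t$ does not vanish, write
\begin{equation}\label{kk}
g=e^{2u}(dt+\alpha)^2+e^{-2u}h,\qquad\beta=e^{2u}*_hd\alpha .
\end{equation}
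With $\Delta=\dv\,{\rm grad}$, put
\begin{align}
{\cal D}&=\Delta_hu-\tfrac12|\beta|_h^2+\lambda e^{-2u},\label{redD}\\
{\cal R}&=\Ric_h-2du\otimes du+\tfrac12\beta\otimes\beta-(2+2\lambda e^{-2u})h.\label{redR}
\end{align}
The standard reduction formulae (see e.g.\ \cite{GH}) give $E(K,K)=-e^{4u}{\cal D}$. The horizontal part of $E$ is ${\cal R}+{\cal D}h$, and its mixed part is $\pm\frac12*_hd(e^{2u}\beta)$. Consequently
\begin{equation}\label{hor}
\hat E|_{\rm horizontal}={\cal R}-\tfrac12(\tr_h{\cal R})h .
\end{equation}
If $h_0$ is the unit round metric on $S^3$, then $dt^2+h_0$ solves (\ref{ew}) with $\lambda=0$.

\section{Instantons}

Let the {\it type} $(m,q)$ be one of $(1,0)$, $(1,\pm1)$, $(\frac54,\pm1)$, and let $c=\sqrt{m^2-q^2}$. For $s>c$ and $t\in\R/8\pi{\bf Z}$ consider
\begin{equation}\label{model}
\bar g=U(dt+\alpha)^2+U^{-1}\big(ds^2+(s^2-c^2)d\Omega^2\big),
\end{equation}
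$$U=\frac{s^2-c^2}{s^2+2ms+c^2},\qquad d\alpha=-2q\,{\rm vol}_{S^2}.$$
These metrics extend smoothly over $s=c$ to complete Ricci-flat manifolds. They are, respectively, the Schwarzschild, Taub-NUT and Taub-bolt instantons \cite{GH,Page}. The field $K=\partial_t$ vanishes exactly on $s=c$. This set is a point for Taub-NUT. In the other cases it is a sphere, the {\it bolt}, of self-intersection $0$ and $\pm1$ respectively. Rotations of $S^2$ lift to isometries preserving $K$.

For $b\in\R^3$ and $\Theta\in S^2$ let $y_b=s\langle b,\Theta\rangle$. This function is smooth and harmonic on the instanton. Hence $\nabla y_b$ is a harmonic vector field, asymptotic to $b$. The Hessian $\nabla^2y_b=O(s^{-2})$ is trace-free and divergence-free, and it is annihilated by the Lichnerowicz Laplacian $\Delta_L=\nabla^*\nabla+\cdots$. It is not zero when $b\neq0$, because $\nabla y_b$ has zeros.

\begin{lm}
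On each of these instantons, a $K$-invariant symmetric tensor $k=O(s^{-2/3})$ with $\Delta_Lk=0$ equals $\nabla^2y_b$ for some $b$.
\end{lm}

The proof is in the Appendix. For $a\in\R^3$ let $\zeta(a)$ be $\nabla^2y_a$ multiplied by a fixed nonnegative bump function of $s$ supported in $[2,3]$. By rotational symmetry we can normalize the bump function so that
\begin{equation}\label{dual}
\frac1{8\pi}\int\langle\zeta(a),\nabla^2y_b\rangle=\langle a,b\rangle .
\end{equation}

\section{Approximate solutions}

{\bf 4.1 Configurations}\\

\noindent
A {\it configuration} $x$ consists of distinct points $x_1,\dots,x_n\in S^3$, $n\geq1$, with types $(m_i,q_i)$ such that $\sum q_i=0$. For two points at distance $s$ let
$$G=\frac{(\pi-s)\cot s}{\pi}.$$
This function is smooth off the diagonal, where $\Delta G=2/\pi$, and $G=1/s+O(1)$. Put
$$\Phi=\sum m_iG(\cdot,x_i),\qquad\Psi=\sum q_iG(\cdot,x_i),\qquad\lambda_0=\frac{2\eps}{\pi}\sum m_i,$$
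where $\eps>0$ is small. Away from the points, $\eps\Delta\Phi=\lambda_0$ and $\Delta\Psi=0$. The {\it energy} of the configuration is
\begin{equation}\label{energy}
W(x)=\sum_{i<j}(m_im_j-q_iq_j)\,G(x_i,x_j).
\end{equation}
We fix the types and let $x$ range over a compact set $\cal C$ of configurations. All constants below are uniform in $x\in\cal C$ and in $\eps$.\\

\noindent
{\bf 4.2 The metric $g_0$}\\

\noindent
The form $2\eps*d\Psi$ is closed on $S^3\setminus x$, and its flux around $x_i$ is $-8\pi\eps q_i$. It is therefore the curvature $d\alpha$ of a connection on a circle bundle with fibre $\R/8\pi\eps{\bf Z}$. The {\it outer metric} on this bundle is (\ref{kk}) with
$$u=-\eps\Phi,\qquad h=(1-\lambda_0)h_0 .$$
The {\it inner metric} at $x_i$ is $\eps^2\bar g$ for the instanton of type $(m_i,q_i)$, with $s$ and $t$ multiplied by $\eps$. We identify $(s,\Theta)$ with geodesic polar coordinates at $x_i$. The two curvature forms differ by a smooth closed form of size $O(\eps)$ on a ball around $x_i$. Using the radial gauge we identify the bundles so that the connections differ by $O(\eps s)$. This identification is unique up to a constant shift of $t$.

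We obtain a compact manifold $M_x$ with a circle action generated by $K=\partial_t$. Let $g_0$ be the inner metric for $s\leq\sqrt\eps$ and the outer metric for $s\geq2\sqrt\eps$. In between we interpolate with a cut-off function of $s/\sqrt\eps$. A rotation of $S^3$ which permutes the $x_i$ and preserves their types lifts to an isometry of $g_0$ preserving $K$. We call such a rotation a {\it symmetry} of $x$.

From now on all tensors are $K$-invariant. Let $s$ be the distance from the nearest $x_i$, continued by the coordinate $s$ on the instantons, and let $\rho=\eps+s$. Near a point $p$ the metric $\rho(p)^{-2}g_0$ has uniformly bounded geometry, once the circle is unwrapped where $\rho\gg\eps$. Let $\|T\|_{j,\nu}$ be the corresponding weighted $C^{j,1/2}$ norm, so that
$$|\nabla^lT|\leq C\|T\|_{j,\nu}\,\rho^{-\nu-l},\qquad l\leq j .$$
Pointwise $O$-estimates include the analogous estimates for derivatives. We write $I_D[f]=(8\pi\eps)^{-1}\int_Df$, both for domains and for hypersurfaces. A region where $\rho$ is comparable to $r$ has $I[1]=O(r^3)$.

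\begin{lm}
$\|E(g_0,\lambda_0)\|_{1,8/3}\leq C\eps^{4/3}$.
\end{lm}
\pf
For $\sqrt\eps\leq s\leq2\sqrt\eps$ the inner and outer metrics both equal
$$(1-2\eps m_i/s)(dt+\alpha)^2+(1+2\eps m_i/s)(ds^2+s^2d\Omega^2)+O(\eps).$$
The inner metric is Ricci-flat. So $E=O(1)$ on the whole region $s\leq2\sqrt\eps$. For the outer metric the terms of first order in $\eps$ cancel in (\ref{redD}), (\ref{redR}) and in the mixed part, which leaves $E=O(\eps^2\rho^{-4})$. Multiplying these bounds by $\rho^{8/3}$ gives the lemma. $\Box$\\

\noindent
{\bf 4.3 Approximate Killing fields}\\

\noindent
For a Killing field $Y$ of $S^3$, let $Y^\eps$ be its horizontal lift for $s\geq2\sqrt\eps$. For $s\leq\sqrt\eps$ near $x_i$ let it be $\nabla y_b$ with $b=Y(x_i)$. Interpolate as before. The two fields differ by $O(\sqrt\eps)$ in the transition region. Therefore, for the metric $g_0$,
\begin{equation}\label{kill}
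\delta^*Y^\eps=O(\eps\rho^{-2}),\qquad PY^\eps=\begin{cases}0,&s\leq\sqrt\eps,\\O(\eps\rho^{-3}),&s\geq\sqrt\eps.\end{cases}
\end{equation}
Let $\Pi$ be the $L^2(g_0)$-orthogonal projection onto the 1-forms that are orthogonal to $K$ and to all $Y^\eps$. The normalized Gram matrix of these seven fields has a nondegenerate limit. Hence the coefficients of $(1-\Pi)\omega$ are bounded by $C\,I_{M_x}[|\omega|]$.

For $a=(a_i)\in\bigoplus T_{x_i}S^3$ let $\zeta(a)$ be the sum of the tensors $\zeta(a_i)$, carried without rescaling to the inner regions. It is supported where $\rho$ is comparable to $\eps$, and there $\zeta(a)=O(\eps^{-2}|a|)$. By (\ref{dual}),
\begin{equation}\label{dual2}
I[\langle\zeta(a_i),\nabla^2y_b\rangle]=\langle a_i,b\rangle .
\end{equation}

\section{Solution of the equations}

We first solve the modified equation
\begin{equation}\label{mod}
E(g,\lambda)=\delta_g^*\omega+\zeta(a),\qquad g=g_0+k,\quad\lamb\mathstrut=\lambda_0+\mu,\quad\omega=\Pi B_{g_0}k,
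\end{equation}
for $k$, $\mu$ and $a$, subject to
\begin{equation}\label{side}
I_{M_x}[k(K,K)]=0,\qquad I_{M_x}[\langle k,\zeta(a')\rangle]=0\ \mbox{ for all }a' .
\end{equation}

\noindent
{\bf 5.1 Linear estimates}\\

\noindent
The linearization of the Ricci tensor is $\frac12\Delta_Lk+\delta^*Bk$. So the linear part of (\ref{mod}) is $Lk-\mu g_0-\zeta(a)$, where
$$Lk=\tfrac12\Delta_Lk+Zk-\lambda_0k+\delta^*(1-\Pi)Bk,$$
$$Zk=2K^\flat\otimes k(K)+2k(K)\otimes K^\flat-2k(K,K)g_0-2|K|^2k .$$
By (\ref{kill}), the last term of $L$ has $\|\cdot\|_{1,8/3}$-norm at most $C\eps\|k\|_{3,2/3}$. Put
$$\|(k,\mu,a)\|=\|k\|_{3,2/3}+|\mu|+\eps^{2/3}|a| .$$

\begin{lm}
For small $\eps$ the equation $Lk-\mu g_0-\zeta(a)=f$ has a unique solution satisfying (\ref{side}), and $\|(k,\mu,a)\|\leq C\|f\|_{1,8/3}$.
\end{lm}
\pf
On invariant tensors $L$ is a compact perturbation of $\frac12(\nabla^*\nabla+1)$. There are as many extra unknowns as side conditions. So the problem has index zero, and only the estimate needs proof. If it fails, there is a sequence with $\eps\to0$, converging configurations, $\|(k,\mu,a)\|=1$ and $\|f\|_{1,8/3}\to0$. We pass to subsequences and take limits on three scales.

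{\it i) The instantons.} After rescaling, $\eps^{2/3}k$ and $\eps^{2/3}a_i$ converge to a solution of $\frac12\Delta_L\bar k=\zeta(\bar a)$ with $\bar k=O(s^{-2/3})$. Pair this with $\nabla^2y_b$ and integrate by parts. The boundary terms tend to zero, so (\ref{dual}) gives $\bar a=0$. Lemma 3.1, (\ref{dual}) and (\ref{side}) then give $\bar k=0$.

{\it ii) The sphere.} Away from the points, $k$ converges to a $t$-independent tensor $2v\,dt^2+\eta\otimes dt+dt\otimes\eta+\kappa$ on $\R\times S^3$. It is $O(s^{-2/3})$, so its singularities are removable. The limit equations are
$$-\Delta v=\mu,\qquad(dd^*+d^*d)\eta=0,\qquad\tfrac12\Delta_L\kappa-2\kappa=(4v+\mu)h_0 .$$
The first gives $\mu=0$ and $v$ constant, and then $v=0$ by (\ref{side}). The second gives $\eta=0$. On trace-free tensors $\frac12\Delta_L-2=\frac12\nabla^*\nabla+1$ is positive. On the trace this operator has the eigenvalues $\frac12j(j+2)-2$, $j\geq0$, none of which is zero. So $\kappa=0$.

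{\it iii) Intermediate scales.} We have shown that $\mu\to0$ and $\eps^{2/3}a\to0$. By the Schauder estimates, $\sup\rho^{2/3}|k|$ stays bounded away from zero. By {\it i)} and {\it ii)} it is attained at points where $\rho\to0$ and $\rho/\eps\to\infty$. Rescaling there gives a nonzero tensor whose components are harmonic on $\R^3\setminus\{0\}$ and bounded by $Cs^{-2/3}$. These components extend over the origin and tend to zero at infinity, so they vanish. This is a contradiction. $\Box$

\begin{lm}
Let $\eps$ be small and $g=g_0+k$ with $\|k\|_{3,2/3}\leq\eps$. If $\Pi\omega=\omega$, then $\|\omega\|_{2,2/3}\leq C\|P_g\omega\|_{0,8/3}$.
\end{lm}
\pf
In these norms $P_g-P_{g_0}$ has size $O(\eps^{1/3})$, so we may take $g=g_0$. We argue as in Lemma 5.1. On an instanton, a decaying solution of $\nabla^*\nabla\omega=0$ vanishes by the maximum principle. On $\R\times S^3$ the limit is $f\,dt+\eta$, with $\Delta f=0$ and $(dd^*+d^*d)\eta=4\eta$. The Hodge eigenvalues on $S^3$ are $j(j+2)$ on exact and $(j+1)^2$ on coexact 1-forms, $j\geq1$. The value 4 belongs precisely to the Killing forms. So the limit is dual to a Killing field, and it vanishes because $\Pi\omega=\omega$. Step {\it iii)} is unchanged. $\Box$\\

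\noindent
{\bf 5.2 The modified equation}

\begin{lm}
For small $\eps$ the system (\ref{mod}), (\ref{side}) has a unique solution with $\|(k,\mu,a)\|\leq\eps$. This solution is smooth, satisfies $\|(k,\mu,a)\|\leq C\eps^{4/3}$, and is preserved by the lifts of the symmetries of $x$. The vector $a=a_\eps(x)$ depends continuously on $x$.
\end{lm}
\pf
We have $|k|\leq C\eps^{-2/3}\|k\|_{3,2/3}$, and the curvature of $g_0$ is $O(\rho^{-2})$. Hence on the ball $\|(k,\mu,a)\|\leq\eps$ the nonlinear part of (\ref{mod}), measured in $\|\cdot\|_{1,8/3}$, has Lipschitz constant at most $C\eps^{-2/3}\eps$. By Lemmas 4.1 and 5.1, inverting the linear part gives a contraction of this ball, with image in a ball of radius $C\eps^{4/3}$. Smoothness follows from ellipticity, and invariance from uniqueness.

To see continuity, identify the manifolds $M_x$ for nearby $x$ by lifting a smooth family of diffeomorphisms of $S^3$ which are rotations near the points. The contraction then depends continuously on $x$, and so does its fixed point. $\Box$\\

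\noindent
{\bf 5.3 Forces}\\

\noindent
Let $g$ be the solution from Lemma 5.3, and write $E=E(g,\lambda)$. By (\ref{bianchi}) and (\ref{mod}), $P_g\omega=-B_g\zeta(a)$. Lemma 5.2 therefore gives
\begin{equation}\label{omega}
|\omega|\leq C\eps^{-1/3}|a|\,\rho^{-2/3}.
\end{equation}
In particular, {\it if $a=0$ then $\omega=0$ and $E=0$.} We now compute $a$.

Fix a small $r_0>0$. Let $D$ be either all of $M_x$ or the region $s\leq r_0$ around one point $x_i$, and let $\nu$ be its outer unit normal. Let $Y$ be a Killing field of $S^3$ of norm at most one.

\begin{lm}
$\displaystyle I_{\partial D}[\hat E(Y^\eps,\nu)]=\sum_{x_i\ {\rm in}\ D}\langle a_i,Y(x_i)\rangle+O(\eps^{1/3}|a|)$.
\end{lm}
\pf
Put $S=\widehat{\delta_g^*Y^\eps}$, so that $\dv\,S=P_gY^\eps$. By (\ref{bianchi}) and (\ref{mod}) the left hand side equals
$$I_D[\langle E,S\rangle]=I_D[\langle\zeta(a),S\rangle]+I_{\partial D}[S(\omega,\nu)]-I_D[\langle\omega,P_gY^\eps\rangle].$$
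Replacing $g_0$ by $g$ in (\ref{kill}) changes $S$ by $O(\eps^{4/3}\rho^{-5/3})$ and $PY^\eps$ by $O(\eps^{4/3}\rho^{-8/3})$. By (\ref{dual2}) the first term is $\sum\langle a_i,Y(x_i)\rangle+O(\eps^{2/3}|a|)$. By (\ref{omega}) the second is $O(\eps^{2/3}|a|)$. The third is at most
$$C\eps^{-1/3}|a|\Big(\int_{\sqrt\eps}^1\eps\,r^{-5/3}dr+\int_\eps^1\eps^{4/3}r^{-4/3}dr\Big)\leq C\eps^{1/3}|a| .\qquad\Box$$

\begin{lm}
If $D$ is the region around $x_i$, then
$$I_{\partial D}[\hat E(Y^\eps,\nu)]=8\pi\eps^2\langle\nabla_{x_i}W,Y(x_i)\rangle+O(\eps^{7/3}).$$
\end{lm}
\pf
Write $g$ in the form (\ref{kk}) near the sphere $\Sigma=\{s=r_0\}\subset S^3$. Up to errors $O(\eps^{4/3})$ in $C^2$,
$$u=-\eps\Phi,\qquad\beta=2\eps\,d\Psi,\qquad h=h_*:=h_0/(1+\lambda).$$
Both $E$ and the $g$-vertical part of $Y^\eps$ are $O(\eps^{4/3})$ there. So, up to $O(\eps^{8/3})$, the quantity in question is the flux through $\Sigma$, in the metric $h$, of the tensor (\ref{hor}) contracted with $Y$. Put
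$${\cal G}(h)=\Ric_h-\tfrac12{\rm scal}_h\,h+(1+\lambda)h,\qquad T[f]=2df\otimes df-|df|^2h_0 .$$
By (\ref{redR}) that tensor is
$${\cal G}(h)-\eps^2\Big(T[\Phi]-T[\Psi]-\frac{2\lambda_0}\eps\Phi h_0\Big)+O(\eps^{7/3}).$$

We have ${\cal G}(h_*)=0$, so the linearization of $\cal G$ at $h_*$ takes divergence-free values. Extend $h-h_*$ smoothly into the ball. Since $Y$ is Killing, the divergence theorem shows that the linearized term has zero flux. Hence the flux of ${\cal G}(h)$ is $O(\eps^{8/3})$.

The tensor in brackets is divergence-free off the points, because $\dv\,T[f]=2\Delta f\,df$. So its flux can be computed in the limit $r_0\to0$. Write $\Phi=m_iG(\cdot,x_i)+\Phi_i$. The term of $T[\Phi]$ quadratic in $G$ contributes a multiple of $\int_\Sigma\langle Y,\nu\rangle=0$. The cross term contributes
$$2m_i\int_\Sigma d\Phi_i(Y)\,\partial_sG\ \longrightarrow\ -8\pi m_i\,d\Phi_i(Y(x_i)).$$
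The remaining terms, including $\Phi h_0$, contribute nothing in the limit. The same computation applies to $\Psi$, with $q$ in place of $m$. Comparison with (\ref{energy}) proves the lemma. $\Box$\\

The values $Y(x_i)$ fill $T_{x_i}S^3$. So the last two lemmas give first $|a|=O(\eps^2)$, and then the leading term of $a$. Since $K$ has zeros, every solution obtained is non-closed. We have proved the following theorem.

\begin{thm}
Let $\cal C$ be a compact set of configurations with given types. For all small $\eps$ there is a continuous map $x\mapsto a_\eps(x)\in\bigoplus T_{x_i}S^3$ on $\cal C$ with the following properties.
\begin{itemize}
\item[1).] If $a_\eps(x)=0$, then $M_x$ carries a non-closed Einstein-Weyl geometry. It is invariant under the circle action and under the lifts of all symmetries of $x$.
\item[2).] $a_\eps=8\pi\eps^2\nabla W+O(\eps^{7/3})$.
\item[3).] $a_\eps(x)$ is invariant under the symmetries of $x$.
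\item[4).] $|\sum\langle a_{\eps,i},Y(x_i)\rangle|\leq C\eps^{1/3}|a_\eps|\,\|Y\|$ for every Killing field $Y$ of $S^3$.
\end{itemize}
\end{thm}

\section{Topology of the solutions}

{\bf 6.1 Simply connected manifolds}\\

\noindent
Each $M_x$ is simply connected, since the fundamental group of the circle bundle is generated by a fibre, which contracts in any of the instantons. We use Fintushel's theorem \cite{Fi}. Together with the Poincar\'e conjecture, it says that a compact simply connected 4-manifold with a nontrivial smooth circle action is diffeomorphic to a connected sum of copies of $S^4$, $S^2\times S^2$, $\CP$ and $\CPb$.

\begin{lm}
Take a cyclic sequence of types with $\sum q_i=0$ in which no two neighbours are both Taub-NUT. For all small $\eps$ there is a configuration $x$ of these types on a great circle with $a_\eps(x)=0$.
\end{lm}
\pf
Place the points at angles $0=\theta_1<\dots<\theta_n<2\pi$. Then
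$$W=\sum_{i<j}(m_im_j-q_iq_j)f(\theta_j-\theta_i),\qquad f(\theta)=(\pi-\theta)\cot\theta/\pi .$$
The function $f$ is strictly convex on $(0,2\pi)$, since the nonconstant Taylor terms of $-z\cot z$ are even and have positive coefficients. It tends to $+\infty$ at both ends. All coefficients in $W$ are nonnegative, and those of neighbours are positive. So $W$ is convex and proper on the open simplex of the variables $\theta_2,\dots,\theta_n$. Let $\cal C$ be a large sublevel set. On its boundary $\nabla W$ points outwards.

The rotations fixing the circle pointwise are symmetries, so each $a_{\eps,i}$ is tangent to the circle. By Theorem 5.1, 2) and Brouwer's theorem, $(a_{\eps,2},\dots,a_{\eps,n})$ vanishes at some point of $\cal C$. (For $n=1$ this step is empty.) Apply Theorem 5.1, 4) to the rotation along the circle. It gives $|a_{\eps,1}|\leq C\eps^{1/3}|a_{\eps,1}|$, so $a_{\eps,1}=0$ too. $\Box$

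\begin{thm}\hfill
\begin{itemize}
\item[1).] A compact simply connected spin 4-manifold carries a non-closed Einstein-Weyl geometry if and only if it is diffeomorphic to $\#\,l\,(S^2\times S^2)$ for some $l\geq0$, where $l=0$ means $S^4$.
\item[2).] Every connected sum of copies of $\CP$ and $\CPb$ with $\chi\geq3|\tau|$ carries such a geometry.
\end{itemize}
\end{thm}
\pf
A non-closed geometry has a Killing field, hence a circle action. So necessity in 1) follows from Fintushel's theorem. For sufficiency apply Lemma 6.1 to $l+1$ Schwarzschild instantons. Then $M_x$ is the boundary of the product of a disc with $S^3$ minus $l+1$ balls, and this boundary is $\#\,l\,(S^2\times S^2)$.

For 2) let $p=|\tau|$. If $p\geq1$, write $\chi=3p+2j$ with $j\geq0$. Alternate $p$ instantons of type $(1,1)$ with $p$ of type $(\frac54,-1)$, and insert $j$ of type $(1,0)$ anywhere. If $p=0$, write $\chi=4+2j$. Take one instanton of each of the types $(\frac54,\pm1)$ and $j$ of type $(1,0)$. Lemma 6.1 applies in both cases.

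The Euler characteristic of $M_x$ equals that of the fixed set, which is the prescribed $\chi$. By the $G$-signature theorem the signature is the sum of the signs of the isolated fixed points, which is $\pm p$. A Taub-bolt contains a sphere of odd self-intersection, so $M_x$ is not spin. Fintushel's theorem and the diffeomorphism $\CP\#(S^2\times S^2)\cong2\CP\#\CPb$ now identify $M_x$, up to orientation, with the given manifold. $\Box$\\

By Wall's theorem \cite{Wall}, simply connected 4-manifolds with the same intersection form become diffeomorphic after adding copies of $S^2\times S^2$. Theorem 6.1 therefore settles the stable existence problem.

\begin{co}
Let $M$ be a compact simply connected 4-manifold. Then $M\#\,l\,(S^2\times S^2)$ carries a non-closed Einstein-Weyl geometry for all large $l$ if and only if $M$ is not spin or $\tau(M)=0$.
\end{co}

\noindent
{\bf 6.2 Fundamental groups}\\

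\noindent
Call a finite subgroup $\Gamma\subset SO(4)$ {\it admissible} if the stabilizer of every point of $S^3$ is cyclic.

\begin{lm}
An admissible group has a character $\xi:\Gamma\to U(1)$ which is injective on every stabilizer.
\end{lm}
\pf
The underlying space $Q$ of the orbifold $S^3/\Gamma$ is an oriented 3-manifold, and the singular set is a link. Let $X$ be the exterior of this link, with meridians $\mu_j$ and orders $p_j$. Then $\Gamma$ is the quotient of $\pi_1(X)$ by the relations $\mu_j^{p_j}=1$, and the nontrivial stabilizers are the conjugates of the groups $\langle\mu_j\rangle$.

The group $H_2(Q;{\bf Z})$ is torsion-free, and it is finite by transfer, so it vanishes. By the exact sequence of the pair $(Q,X)$, the meridians form a basis of a free abelian subgroup of $H_1(X;{\bf Z})$. Put $\xi(\mu_j)=e^{2\pi i/p_j}$. As $U(1)$ is divisible, $\xi$ extends to $H_1(X;{\bf Z})$, and the extension descends to $\Gamma$. $\Box$

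\begin{lm}
After conjugation, an admissible group is contained in finite subgroups $\Gamma'\subset SO(4)$ of arbitrarily large order which have a non-cyclic stabilizer.
\end{lm}
\pf
Write $SO(4)=(SU(2)\times SU(2))/\pm1$. Let $\Gamma_l$ and $\Gamma_r$ be the two projections of the preimage of $\Gamma$. By Lemma 6.2 the commutator subgroup of $\Gamma$ acts freely on $S^3$. So one of its two projections is cyclic \cite[Theorem 4.10]{Sc}. The binary tetrahedral, octahedral and icosahedral groups have nonabelian commutator subgroups. Hence one of $\Gamma_l$, $\Gamma_r$ is cyclic or binary dihedral.

Enlarge each factor of this kind to a binary dihedral group of large order divisible by 8. After conjugation both factors contain the standard quaternion group. Let $\Gamma'$ be their product modulo $\pm1$. The stabilizer of $1\in S^3$ contains the conjugations by $i$, $j$ and $k$, so it is not cyclic. $\Box$

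\begin{lm}
Let $\Gamma'\subset SO(4)$ be a finite group with a non-cyclic stabilizer. For all small $\eps$ there is a free orbit $x=\Gamma'p$ which, with all types equal to $(1,0)$, satisfies $a_\eps(x)=0$.
\end{lm}
\pf
The points with nontrivial stabilizer form a finite union $\Lambda$ of great circles, at least two of which meet. Hence $\chi(S^3\setminus\Lambda)=\chi(\Lambda)<0$. The function
$$w(p)=\sum_{\gamma\neq1}G(p,\gamma p)$$
is proper and bounded below on $S^3\setminus\Lambda$.

It has no critical points near $\Lambda$. Indeed, let $p'\in\Lambda$ have stabilizer $H$, and let $p_1$ be the component of $p\in\R^4$ orthogonal to the fixed space of $H$. The field $p_1-|p_1|^2p$ is tangent to $S^3$. For $1\neq\gamma\in H$ the derivative of $\log|p-\gamma p|$ along it is $1-|p_1|^2$. The terms of $w$ with $\gamma\notin H$ are smooth near $p'$. So the derivative of $w$ along this field tends to $-\infty$ as $p\to p'$.

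A large sublevel set $\cal C$ of $w$ is therefore a compact manifold with $\chi({\cal C})<0$, on whose boundary $\nabla w$ points outwards. By Theorem 5.1, 2), the component of $\eps^{-2}a_\eps(\Gamma'p)$ at $p$ is a continuous vector field on $\cal C$ converging uniformly to $4\pi\nabla w$. By the Poincar\'e-Hopf theorem it has a zero. There all the other components vanish too, by Theorem 5.1, 3). $\Box$

\begin{thm}
A group is the fundamental group of a compact oriented 4-manifold with a non-closed Einstein-Weyl geometry if and only if it is isomorphic to an admissible subgroup of $SO(4)$. Each such group occurs for infinitely many homotopy types. If the group is not cyclic, the automorphism group of the geometry is 1-dimensional.
\end{thm}
\pf
{\it Existence.} Let $\Gamma$ be admissible. Take $\xi$, $\Gamma'$ and $x$ from Lemmas 6.2--6.4. The circle bundle is trivial. Let $\gamma\in\Gamma$ act on $M_x$ by the product lift of $\gamma$, followed by the rotation of the circle by $\xi(\gamma)$. This action preserves the orientation and the geometry given by Theorem 5.1.

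The action is free. The instantons are permuted freely, and an element $\gamma\neq1$ which fixes a point of $S^3$ rotates the fibre over it by $\xi(\gamma)\neq1$. So $M_x/\Gamma$ has fundamental group $\Gamma$. Its Euler characteristic $2|\Gamma'|/|\Gamma|$ can be made arbitrarily large.

{\it Necessity.} Let $M$ carry a non-closed geometry, and put $\Gamma=\pi_1(M)$. By Section 2.1, $\Gamma$ is finite, $\chi(M)>0$, and $M$ has an effective circle action. This action has a fixed point. So it lifts to an effective circle action on the universal cover $\tilde M$, commuting with $\Gamma$. The orbit space $\tilde M/S^1$ is a simply connected 3-manifold whose boundary is the image of the fixed surfaces \cite{Fi}. These surfaces are therefore spheres. Coning them off gives a homotopy 3-sphere, hence $S^3$, on which $\Gamma$ acts preserving orientation.

We examine the stabilizers. That of an isolated fixed point is trivial, since $\Gamma$ acts freely on $\tilde M$. An element preserving a fixed sphere preserves its normal orientation, and hence its orientation. It therefore has a fixed point and is trivial. In particular the action on $S^3$ is faithful. The stabilizer of a circle orbit acts freely on that orbit and commutes with its rotations, so it is cyclic.

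The action is locally linear by the slice theorem for $\Gamma\times S^1$. (At an exceptional orbit of order $p$, use the map $z\mapsto z^p$ on the normal plane.) A locally linear action of a finite group on a closed 3-manifold is smoothable \cite{KL}, and a smooth one on $S^3$ is conjugate to an orthogonal action \cite{DL}. So $\Gamma$ is isomorphic to an admissible group.

{\it Symmetry.} Automorphisms of the geometry preserve the pair $(g,K)$ of unit volume. They form a compact group, and $K$ is central in its Lie algebra. If this group has dimension at least two, a 2-torus acts effectively on $M$. Any such action has fixed points and lifts to $\tilde M$. The orbit space of the lift is a polygon whose vertices are the fixed points \cite{OR}. The group $\Gamma$ permutes the vertices freely and preserves their cyclic order. Hence $\Gamma$ is cyclic. $\Box$

\section{Appendix}

Here we prove Lemma 3.1. Elliptic estimates give $\nabla^jk=O(s^{-2/3-j})$. On a Ricci-flat manifold $\Delta_L$ commutes with $\tr$ and $B$. So $\tr\,k$ and $Bk$ vanish by the maximum principle, and $k$ solves the linearized vacuum equations.\\

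\noindent
{\it 1) Taub-NUT.} The metric is hyperk\"ahler, and $K$ is triholomorphic. The three parallel complex structures identify the trace-free tensor $k$ with three invariant 2-forms $\eta$, of duality opposite to that of the K\"ahler forms. Under this identification $\Delta_L$ becomes the Hodge Laplacian. Integration by parts, with a boundary term $O(s^{-1/3})$, shows that each $\eta$ is closed.

Then $i_K\eta=df$, where $f=O(s^{1/3})$ is smooth and invariant, and $f$ determines $\eta$. For this duality the equation $d\eta=0$ says that $f/U$ is harmonic on $\R^3\setminus\{0\}$. So $f/U$ is a combination of $1$ and $1/s$, and $\eta$ is unique up to a factor. The space of solutions $k$ thus has dimension at most three, and is spanned by the $\nabla^2y_b$.\\

\noindent
{\it 2) Reduction to the static case.} Now let $c>0$. Put $N=e^{2u}=|K|^2$ and $V=\sqrt N$. For an invariant Ricci-flat metric one has $N^2*_hd\alpha=d\psi$, and the potentials ${\cal E}_\pm=N\pm\psi$ satisfy
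\begin{equation}\label{ernst}
N\Delta_h{\cal E}_\pm=|d{\cal E}_\pm|^2,\qquad\Ric_h=\frac{d{\cal E}_+\,d{\cal E}_-}{2N^2}
\end{equation}
(symmetric product). The quotient $\{s\geq c\}$ is simply connected. So $k$ gives a solution $(\dot h,\dot N,\dot\psi)=O(s^{-2/3})$ of the linearization of (\ref{ernst}). Use the distance from the bolt as boundary coordinate. Then $V$, $h/N$, $\alpha$ and their variations are smooth up to the boundary. Moreover $\psi={\rm const}+O(V^4)$ there, and the same holds for $\dot\psi$.

Equations (\ref{ernst}) are invariant under the Ehlers transformations \cite{GH} which fix $h$ and multiply $(1-{\cal E}_\pm)/(1+{\cal E}_\pm)$ by reciprocal positive constants. These apply one M\"obius map to both $\psi+N$ and $\psi-N$. So they preserve the stated behaviour at the boundary and at infinity. For the metrics (\ref{model}), with arbitrary real $(m,q)$,
$$\frac{1-{\cal E}_\pm}{1+{\cal E}_\pm}=\frac{m\mp q}s .$$
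One such transformation therefore takes our instanton to the solution with parameters $(c,0)$, and takes the family (\ref{model}) to itself. We apply it and keep the same notation. We shall subtract variations of $(m,q)$, comparing the solutions at equal values of $s-c$.

The linearized equations now decouple, and $\dv_h(N^{-2}\nabla\dot\psi)=0$. After subtracting a variation of $q$, the boundary value of $\dot\psi$ is zero. Multiply the equation by $\dot\psi$ and integrate. Both boundary terms vanish, so $\dot\psi=0$.\\

\noindent
{\it 3) Static variations.} Put
$$\phi=\frac{1-V}{1+V},\qquad\gamma=\frac h{(1-\phi^2)^2},\qquad w=\phi^{-2},\qquad p=\frac{|d\phi|_\gamma^2}{\phi^4}.$$
All of these are smooth up to the boundary, where $w=1$. The static equations $\Delta_hu=0$, $\Ric_h=2du\otimes du$ become $\Delta_\gamma\phi=0$ and
$$(1-\phi^2)\Ric_\gamma=-2\phi\nabla^2\phi+6d\phi\otimes d\phi-2|d\phi|^2\gamma .$$
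So $\gamma$ is scalar-flat, and
\begin{equation}\label{static}
\nabla^2w=2p\gamma+w(w-1)\Ric_\gamma,\qquad|dw|^2=4wp .
\end{equation}
Differentiating the second equation gives $dp=\frac12(w-1)\Ric_\gamma(\nabla w,\cdot)$.

For Schwarzschild, $\gamma$ is the flat metric on $\{z\in\R^3:|z|\geq c/2\}$, with $w=4|z|^2/c^2$ and $p=4/c^2$. The variation $S$ of $\Ric_\gamma$ is therefore trace-free and divergence-free, and
$$d\dot p=\tfrac12(w-1)S(\nabla w,\cdot).$$
In particular $\dot p$ is constant on the boundary. After subtracting a variation of $m$, this constant is zero. Since the background $\nabla^2w$ is pure trace,
$$\dv\big(\nabla\dot p/(w-1)\big)=0,$$
and the vector field in brackets is smooth up to the boundary. Multiply by $\dot p=O(s^{1/3})$ and integrate. The term at infinity is $O(s^{-1/3})$, so $\dot p=0$.

Hence $S(\nabla w,\cdot)=0$. On each sphere $|z|={\rm const}$ the tensor $S$ is then trace-free and divergence-free, so $S=0$. In dimension three this means that $\dot\gamma$ has zero linearized curvature. Thus $\dot\gamma={\cal L}_{X_0}\gamma$ for a vector field $X_0$, smooth up to the boundary. By (\ref{static}) the function $f=\dot w-X_0(w)$ satisfies $\nabla^2f=0$ and $\langle dw,df\rangle=2pf$. So $f$ is linear and homogeneous in $z$. Adding a constant vector to $X_0$ makes $f=0$. Then $X_0$ is tangent to the boundary, because $\dot w=0$ there.\\

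\noindent
{\it 4) Conclusion.} Undo the Ehlers transformation. We have shown that $(\dot h,\dot N,\dot\psi)$ is a Lie derivative along $X_0$ plus a variation of $(m,q)$. Consider the flux of $d\alpha$ and the boundary value of $|dN|_h$. For (\ref{model}) they equal $-8\pi q$ and $1/(m+c)$. The first is topological, and the second is twice the rate at which $K$ rotates the normal plane of the bolt. So neither is changed by $k$. Nor are they changed by $X_0$. Therefore the variation of $(m,q)$ is zero.

It follows that $\dot\alpha-i_{X_0}d\alpha=df_0$ for some function $f_0$. Thus $k={\cal L}_X\bar g$, where $X$ is the horizontal lift of $X_0$ plus $f_0K$. The field $X$ is Lipschitz across the bolt. Since $Bk=0$ it is weakly harmonic, and so it is smooth.

The decay of $\dot\gamma$ gives $\nabla^2X_0=O(s^{-5/3})$. After subtracting a rotational Killing field we therefore have $X=O(s^{1/3})$. Use the frame formed by $K$ and the horizontal lifts of the Cartesian coordinate fields. In this frame the components of the harmonic field $X$ have Euclidean Laplacian $O(s^{-8/3})$. As they grow sublinearly, they converge at infinity. Subtract the harmonic field $\nabla y_b+{\rm const}\cdot K$ with the same limit. The difference vanishes by the maximum principle. Hence $k=2\nabla^2y_b$. $\Box$

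\end{document}
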